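\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\hbar}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aut}{Aut}

\title{On the quantization of Poisson brackets\\ on singular varieties}
\author{Claude}
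\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we prove that every Poisson bracket on a complex affine variety
with rational singularities can be quantized. The main step holds for arbitrary
normal singularities: a Poisson bracket on a normal variety extends to each of
its terminal models. It follows that every Poisson variety has an algebroid
quantization after a projective birational modification. We also prove that all
Poisson brackets on normal affine surfaces can be quantized, and we construct a
Poisson bracket on a normal affine threefold which cannot.
\end{abstract}

\section{Introduction}

A formal associative deformation of a commutative algebra $A$ determines a
Poisson bracket on $A$, the leading term of the commutator. The quantization
problem asks which brackets arise in this way. Donin \cite{Do} considered it for
general commutative algebras, and noted that he knew no nonquantizable bracket on
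a ``good'' algebra. Using Fedosov's method he showed, among other things, that a
Poisson bracket on a reduced affine variety can be quantized after a suitable
divisor is removed.

For smooth affine varieties every bracket can be quantized, by Kontsevich's
formality theorem \cite{K1} and its algebraic versions \cite{K2}, \cite{VdB},
\cite{Ye}. On a smooth variety which is not affine one obtains in general an
algebroid rather than a sheaf of algebras. In the opposite direction, Mathieu
\cite{Ma} found nonquantizable brackets on some finite-dimensional algebras with
nilpotent elements. The case of singular varieties, which lies in between, is
raised as a question in \cite{K2}.

Several classes of singular varieties have been treated since. Conical symplectic
singularities are quantized by means of crepant partial resolutions (see
\cite{BK}, \cite{Lo}); here the bracket is nondegenerate on the smooth locus.
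Filip \cite{Fi} quantized all Poisson brackets on affine toric varieties. Pridham
\cite{Pr} quantized all Poisson brackets on local complete intersections,
including Deligne--Mumford stacks. His method requires a perfect cotangent
complex, and among ordinary varieties only local complete intersections have one.

In this paper we prove that \emph{every Poisson bracket on an affine variety with
rational singularities can be quantized} (Theorem \ref{main}). In fact it is
enough that the variety be normal and that $H^1(\Xt,\cO)=H^2(\Xt,\cO)=0$ for a
resolution $\Xt$. No condition is put on the bracket. Varieties with rational
singularities include the normal toric varieties, the symplectic singularities,
all Kawamata log terminal varieties, and all quotients of smooth affine varieties
by reductive groups.

It would be natural to quantize a resolution and take global sections. However, a
Poisson bracket usually acquires poles under blowing up, and there may be no
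resolution to which it extends (see \cite{Po}, \cite{LMPZ}). We show that the
minimal model program removes all these poles: \emph{a Poisson bracket on any
normal variety extends to each of its terminal models} (Theorem \ref{ext}).
Outside a subset of codimension four, a terminal variety is the coarse space of a
local complete intersection stack. Pridham's theorem applies to this stack, and
the omitted subset is too small to affect the cohomology groups that matter. As a
consequence, every Poisson variety has an algebroid quantization after a
projective birational modification, with no divisor removed.

The last two sections deal with singularities that are not rational. We prove
that \emph{every Poisson bracket on a normal affine surface can be quantized}
(Theorem \ref{surf}), and that \emph{there is a nonquantizable Poisson bracket on
a normal affine threefold} (Theorem \ref{counter}). Thus the vanishing hypothesis
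cannot be dropped, and among normal varieties quantization first fails in
dimension three.

Besides \cite{Pr}, this paper owes much to the work of Kebekus and Schnell
\cite{KS}. The lemma of Section \ref{S3} is a variant of their extension
criterion for differential forms, and it is proved by their method.

\section{Poisson brackets and deformations of sheaves}
\label{S2}

We work over $\C$. Varieties are reduced, irreducible and quasi-projective, and
resolutions are projective. For the singularities of the minimal model program we
follow \cite{KM}.

Let $f$ be a Poisson bracket on a commutative algebra $A$. A \emph{quantization}
of $f$ is an associative unital $\C[[\h]]$-algebra $A_\h$, complete in the
$\h$-adic topology and without $\h$-torsion, together with an isomorphism
$A_\h/\h A_\h=A$ such that
$$ab-ba\equiv\h f(a,b)\pmod{\h^2}.$$
A linear section $A\to A_\h$ identifies $A_\h$ with $A[[\h]]$, and the product
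takes the form $\sum\h^iF_i(a,b)$. We call the quantization \emph{symmetric} if
the section can be chosen so that $F_i(b,a)=(-1)^iF_i(a,b)$ for all $i$. Then
$F_1=f/2$ is skew-symmetric, as is assumed in \cite{Do}.

Now let $\cV$ be a variety with the Zariski topology, or a separated
Deligne--Mumford stack of finite type with the \'etale topology, and let $f$ be a
Poisson bracket on $\cO_\cV$. A \emph{sheaf quantization} is a sheaf of algebras
$\cA=\varprojlim\cA/\h^k\cA$ satisfying the same conditions.

An \emph{algebroid quantization} (see \cite{K2}, \cite{Ye}) consists of the
following data. There is a gerbe $\cG$ on $\cV$, i.e.\ a stack of groupoids which
locally has objects, any two of them being locally isomorphic. To each local
object $P$ a sheaf quantization $\cA_P$ is assigned functorially. Finally, there
are functorial identifications $\Aut(P)=1+\h\cA_P$, under which $\Aut(P)$ acts on
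$\cA_P$ by conjugation. An algebroid deformation of $\cO_\cV$, given as a stack of
linear categories, yields such data: $P$ is an object together with an isomorphism
of its reduction with $\cO_\cV$, and $\cA_P$ is its sheaf of endomorphisms.

Passing to the opposite algebras and replacing $\h$ by $-\h$ gives another
algebroid quantization of the same bracket. If it is equivalent to the original
one, the quantization is called \emph{self-dual}. We will use the following result
(see the second corollary in the introduction of \cite{Pr}).

\begin{theorem}[Pridham]
\label{prid}
If $\cV$ has only local complete intersection singularities, then every Poisson
bracket on $\cO_\cV$ has a self-dual algebroid quantization.
\end{theorem}

The passage from algebroids to algebras is standard.

\begin{proposition}
\label{glob}
Let $\cG$ be an algebroid quantization of $f$ on $\cV$.

a) If $H^1(\cV,\cO)=0$, then $H^0(\cV,\cA)$ is a quantization of $H^0(\cV,\cO)$
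for every sheaf quantization $\cA$, and any two global objects of $\cG$ are
isomorphic.

b) If $H^2(\cV,\cO)=0$, then $\cG$ has a global object $P$.

c) If both groups vanish and $\cG$ is self-dual, then the quantization
$H^0(\cV,\cA_P)$ is symmetric.
\end{proposition}

\begin{proof}
a) The maps $H^0(\cA/\h^{k+1})\to H^0(\cA/\h^k)$ are surjective. Hence
$H^0(\cA)\to H^0(\cA/\h^k)$ is surjective, and its kernel is $\h^kH^0(\cA)$. This
gives the first assertion.

Two global objects $P,P'$ become isomorphic on a finite affine covering
$\{U_i\}$, so they differ by a cocycle $g_{ij}\in1+\h\cA_P$. All intersections of
the $U_i$ are affine, so the covering computes $H^*(\cV,\cO)$. If
$g_{ij}\equiv1\pmod{\h^l}$, then the coefficients of $\h^l$ form a \v Cech cocycle
in $\cO$. It is a coboundary. After correcting the local isomorphisms by elements
of $1+\h^l\cA_P$, we have $g_{ij}\equiv1\pmod{\h^{l+1}}$. These corrections
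converge.

b) Choose objects $P_i$ on a finite affine covering. By a), there are
isomorphisms $\varphi_{ij}:P_j\to P_i$ on the intersections. If the automorphisms
$\varphi_{ij}\varphi_{jk}\varphi_{ik}^{-1}$ are congruent to $1$ modulo $\h^l$,
their coefficients of $\h^l$ form a \v Cech $2$-cocycle in $\cO$. We correct the
$\varphi_{ij}$ order by order as above. In the limit they glue the $P_i$.

c) Self-duality and the uniqueness of $P$ give an anti-automorphism $S$ of
$A_\h=H^0(\cA_P)$ which sends $\h$ to $-\h$ and is the identity modulo $\h$.
Replacing $S$ by $S\exp(-\frac12\log S^2)$, we may assume that $S^2=1$. If $j$ is
any linear section, then $(j+Sj)/2$ is a section with the required property.
\end{proof}

\section{A lemma on differential forms}
\label{S3}

Kebekus and Schnell \cite[Theorem 1.1]{KS} reduce the regularity of a form on a
resolution of a complex space to the regularity of certain forms of top degree.
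Their test uses the differentials of all functions on the space. We need to know
that the coordinates of one generically finite map are sufficient.

\begin{lemma}
\label{forms}
Let $W$ be a smooth variety of dimension $n$, and let
$r=(x_1,\dots,x_n):W\to\mathbb{A}^n$ be a surjective projective morphism. Let
$\alpha$ be a rational $q$-form on $W$. Suppose that the $n$-forms
$$\alpha\wedge dx_I\quad(|I|=n-q),\qquad d\alpha\wedge dx_J\quad(|J|=n-q-1)$$
are all regular on $W$. Then $\alpha$ is regular on $W$.
\end{lemma}

\begin{proof}
We use filtered right $D$-modules $(M,F)$. The de Rham complex $\DR(M)$ has the
term $M\otimes\wedge^iT$ in degree $-i$, and its subcomplex $F_j\DR(M)$ has the
term $F_{j-i}M\otimes\wedge^iT$. Give $\omega_W$ the filtration with
$F_{-n-1}=0$ and $F_{-n}=\omega_W$. Then
$$\gr^F_{-q}\DR(\omega_W)=\Omega^q_W[n-q].$$
We need two theorems of Saito \cite[2.3.7, 5.3.1, 5.4.3]{Sa}; see also \cite{KS}.
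First, $\gr^F\DR$ commutes with the direct image under $r$. Second, in the
filtered derived category the direct image $r_+(\omega_W,F)$ is the direct sum of
its shifted cohomology modules, and each of these is a direct sum of filtered
modules with strict support. Strict support means that the support is irreducible
and that no nonzero submodule or quotient has smaller support.

Let $(M,F)$ be the summand of the zeroth cohomology module with strict support
$\mathbb{A}^n$. Over the dense open set $U$ where $r$ is finite and \'etale, $M$
is the whole direct image, namely $r_*\omega_W$ with the filtration jumping at
$-n$. The $\cO$-torsion of $M$ is a $D$-submodule supported outside $U$, so it is
zero. Hence $M$ is contained in the sheaf of rational $n$-forms on $W$, and
$F_{-n-1}M=0$.

Put $k=n-q$. The complex $\gr^F_{-q}\DR(M)$ begins in degree $-k$, and its
cohomology in this degree is
$$K^q=\{a\in F_{-n}M\otimes\wedge^kT:\ da\in F_{-n}M\otimes\wedge^{k-1}T\}.$$
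By the two theorems, $K^q$ is a direct summand of $r_*\Omega^q_W$. Over $U$ the
inclusion is the isomorphism given by contraction of $n$-forms with $k$-vectors.
Since $r_*\Omega_W^q$ has no torsion, $K^q=r_*\Omega^q_W$. For $q=n$ this says
that $F_{-n}M=r_*\omega_W$.

At the generic point, $\DR(M)$ is the de Rham complex of rational forms on $W$.
The forms $\alpha$ and $d\alpha$ correspond to
$$\sum_I\pm(\alpha\wedge dx_I)\otimes\partial_I\qquad\text{and}\qquad
\sum_J\pm(d\alpha\wedge dx_J)\otimes\partial_J.$$
So the hypothesis means that $\alpha$ is a section of $K^q$.
\end{proof}

\section{Poisson brackets and terminal models}
\label{S4}

By a $p$-vector field on a normal variety we mean a section of $\wedge^pT$ over
the smooth locus. Functions on a normal variety extend across subsets of
codimension two, so this is the same as a skew-symmetric $p$-derivation of the
structure sheaf.

A \emph{terminal model} of a normal variety $X$ is a projective birational
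morphism $\rho:Y\to X$ such that $Y$ has terminal singularities and $K_Y$ is
$\rho$-nef. Every normal variety has one, by \cite{BCHM} (see
\cite[Theorem 1.33]{Kol}). For a surface it is the minimal resolution.

\begin{theorem}
\label{ext}
Let $X$ be a normal variety and $\rho:Y\to X$ a terminal model. Then every
$p$-vector field $\sigma$ on $X$ extends to $Y$. In particular, every Poisson
bracket on $X$ extends to a Poisson bracket on $Y$.
\end{theorem}

\begin{proof}
We may assume that $X=\Spec A$ is affine of dimension $n$ and that $1\le p\le n$.
Fix a prime divisor $E\subset Y$. We have to show that $\sigma$ has no pole along
$E$. To do so we convert $\sigma$ into a differential form, by contracting it with
a root of a pluricanonical form.

The divisor $K_Y$ is $\rho$-nef, and it is $\rho$-big because $\rho$ is
birational. By the relative base point free theorem \cite[Theorem 3.24]{KM}, there
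is $m\ge1$ such that $mK_Y$ is Cartier and globally generated. Let
$\mu:\Xt\to Y$ be a resolution, and denote the strict transform of $E$ by the same
letter. We have $mK_{\Xt}=\mu^*(mK_Y)+G$, where $G$ is effective and
$\mu$-exceptional. Hence
$$H:=H^0(\Xt,mK_{\Xt})=H^0(Y,mK_Y),$$
and every element of $H$ is divisible by the local equations of $G$. By Bertini's
theorem there is $t\in H$ with divisor $B+G$, where $B$ is smooth (possibly empty)
and does not contain $E$.

The space $H$ does not depend on the resolution of $X$, and every derivation of
$A$ lifts to the functorial resolution \cite[Section 4]{GKK}. Therefore the Lie
derivative $L_\xi$ preserves $H$ for every derivation $\xi$ of $A$.

Write $t=u\eta^m$, with a rational function $u$ and a rational $n$-form $\eta$.
Let $W$ be a resolution of the normalization of $\Xt$ in the field
$\C(X)(u^{1/m})$, chosen to be an isomorphism over the smooth locus. Put
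$\tau=u^{1/m}\eta$, so that $\tau^m=t$. Over the complement of $B\cup G$, the map
$W\to\Xt$ is finite and \'etale, and $\tau$ generates $\omega_W$. We claim that
\begin{equation}
\label{reg}
(t'/t)\,\tau\ \text{ is regular on $W$ for every }t'\in H.
\end{equation}
Indeed, locally on $\Xt$ we can write $t=bg\eta_0^m$ and $t'=b'g\eta_0^m$. Here
$\eta_0$ generates $\omega_{\Xt}$, the functions $b$ and $g$ are equations of $B$
and $G$, and $b'$ is regular. The measure $|(t'/t)\tau|^2$ is the pullback of
$$|b'|^2\,|g|^{2/m}\,|b|^{2/m-2}\,|\eta_0|^2 .$$
This is locally integrable, because $B$ is smooth and $2/m-2>-2$. As $W\to\Xt$ is
generically finite, the pullback is locally integrable on $W$. A locally square
integrable rational $n$-form on a smooth variety has no poles, which proves
(\ref{reg}). Taking $t'=t$ and $t'=L_\xi t$, we see that the forms
\begin{equation}
\label{lie}
\tau\qquad\text{and}\qquad L_\xi\tau=\frac{L_\xi t}{mt}\,\tau
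\end{equation}
are regular on $W$, for every derivation $\xi$ of $A$.

Choose $x_1,\dots,x_n\in A$ defining a finite map $X\to\mathbb{A}^n$. The induced
map $W\to\mathbb{A}^n$ is projective and surjective. Consider the rational
$(n-p)$-form $\alpha=\iota_\sigma\tau$ on $W$. For $|I|=p$ we have
$$\alpha\wedge dx_I=\pm\sigma(dx_I)\,\tau,$$
which is regular since $\sigma(dx_I)\in A$. For $|J|=p-1$, the vector field
$\xi=\sigma(dx_J,\,\cdot\,)$ is a derivation of $A$, and
$\alpha\wedge dx_J=\pm\iota_\xi\tau$. By Cartan's formula,
$$d\alpha\wedge dx_J=\pm d(\iota_\xi\tau)=\pm L_\xi\tau,$$
which is regular by (\ref{lie}). By Lemma \ref{forms}, $\alpha$ is regular on $W$.

Over the generic point of $E$ the covering is \'etale and $\tau$ is a volume form.
So the regularity of $\iota_\sigma\tau$ implies that of $\sigma$. For a Poisson
bracket, the Jacobi identity holds on $Y$ because it holds on a dense open set.
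\end{proof}

\begin{remark}
If $X$ is Gorenstein with canonical singularities, one can take for $\tau$ a local
volume form on $X$, and the theorem follows from the extension theorem for forms
of \cite{GKKP}. On a general normal variety, forms need not extend to a terminal
model. Polyvector fields do, even when $K_X$ is not $\mathbb{Q}$-Cartier.
\end{remark}

\section{Stack associated to a terminal variety}
\label{S5}

Let $Y$ be a variety of dimension $n$ with terminal singularities. Such
singularities are rational, hence Cohen--Macaulay
\cite[Theorems 5.22 and 5.10]{KM}. Consider the canonical covering stack of
Kawamata \cite{Kaw},
$$\cY=\Big[\Spec_Y\Big(\bigoplus_{i\in\mathbb{Z}}\cO_Y(iK_Y)\Big)\Big/
\mathbb{G}_m\Big],\qquad \kappa:\cY\to Y.$$
It has the following local description. Let $r$ be the index of $K_Y$ at a point,
and let $V$ be an affine neighborhood on which $rK_Y$ is trivial. Then
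$\kappa^{-1}V=[V'/\mu_r]$, where $V'\to V$ is the index one cover. The variety
$V'$ is terminal, $K_{V'}$ is Cartier, and $V'\to V$ is \'etale over the smooth
locus of $V$ \cite[5.19--5.21]{KM}. Thus $\cY$ is a normal separated
Deligne--Mumford stack with coarse space $Y$, and $R\kappa_*\cO_\cY=\cO_Y$.

Denote by $\cY^\circ\subset\cY$ the open substack where $\cY$ is a local complete
intersection.

\begin{proposition}
\label{stack}
a) Every Poisson bracket on $Y$ lifts to a Poisson bracket on $\cY^\circ$.

b) For every open set $V\subset Y$ and every $i\le2$, the natural map
$$H^i(V,\cO)\to H^i(\cY^\circ\cap\kappa^{-1}V,\cO)$$
is an isomorphism.
\end{proposition}

\begin{proof}
a) The map $\kappa$ is an isomorphism over the smooth locus of $Y$. The complement
of this locus has codimension at least two in the normal stack $\cY$, so the
bracket extends.

b) Let us show that each index one cover $V'$ is a local complete intersection
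outside a closed subset of codimension at least four. For $n\le2$ it is smooth.
Suppose that $n\ge3$ and that the locus $Z$ where the property fails has dimension
at least $n-3$. The intersection $T$ of $V'$ with $n-3$ general hyperplanes
contains a point $z\in Z$. The threefold $T$ is terminal and $K_T$ is Cartier
\cite[Lemma 5.17]{KM}. By Reid's theorem \cite[Corollary 5.38]{KM}, such a
threefold has only hypersurface singularities. So the embedding dimension of $V'$
at $z$ is at most $4+(n-3)=n+1$. Then $V'$ is a hypersurface at $z$, a
contradiction.

It follows that $\cY^\circ=\kappa^{-1}Y^\circ$, where $Y\setminus Y^\circ$ is
closed of codimension at least four. Since $Y$ is Cohen--Macaulay, the cohomology
of $\cO_V$ with supports in $V\setminus Y^\circ$ vanishes in degrees at most
three. Hence $H^i(V,\cO)=H^i(V\cap Y^\circ,\cO)$ for $i\le2$. It remains to use
$R\kappa_*\cO_\cY=\cO_Y$.
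\end{proof}

\section{Quantization}
\label{S6}

Let $X$ be a normal variety and $\nu:\Xt\to X$ a resolution. The sheaves
$R^i\nu_*\cO_{\Xt}$ do not depend on $\nu$, and $X$ has rational singularities if
they vanish for all $i>0$.

\begin{theorem}
\label{main}
Let $X$ be a normal variety with $R^1\nu_*\cO_{\Xt}=R^2\nu_*\cO_{\Xt}=0$, for
example a variety with rational singularities. Let $f$ be any Poisson bracket on
$X$.

a) The bracket $f$ has an algebroid quantization.

b) If $H^2(X,\cO)=0$, then $f$ has a sheaf quantization.

c) If $X=\Spec A$, then the bracket $f$ on $A$ has a symmetric quantization.
\end{theorem}

\begin{proof}
Choose a terminal model $\rho:Y\to X$, and let $q:\cY^\circ\to X$ be the
restriction of $\rho\kappa$. By Theorem \ref{ext} and Proposition \ref{stack} a),
the bracket $f$ lifts to $\cY^\circ$. By Theorem \ref{prid} it has a self-dual
algebroid quantization $\cG$ there.

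Since $Y$ has rational singularities, $R^i\rho_*\cO_Y=R^i\nu_*\cO_{\Xt}$. Since
$X$ is normal, $\rho_*\cO_Y=\cO_X$. So for every affine open set $U\subset X$,
Proposition \ref{stack} b) gives
$$H^0(q^{-1}U,\cO)=\cO_X(U),\qquad H^1(q^{-1}U,\cO)=H^2(q^{-1}U,\cO)=0.$$
The first equality respects the brackets. By Proposition \ref{glob}, $\cG$ has an
object $P$ over $q^{-1}U$, this object is unique up to isomorphism, and
$H^0(q^{-1}U,\cA_P)$ is a symmetric quantization of $\cO_X(U)$. For $U=X$ this is
c).

In general, the same statements show that the stack $U\mapsto\cG(q^{-1}U)$ is a
gerbe on $X$ and that the sheaves $q_*\cA_P$ are sheaf quantizations of $f$. The
automorphism sheaf of $P$ in this gerbe is $1+\h q_*\cA_P$. This proves a), and b)
follows from Proposition \ref{glob} b).
\end{proof}

\begin{remark}
As in \cite{Do}, a quantization of $A$ is a deformation of $A$ as an abstract
algebra. We do not assert that the $F_i$ can be taken to be bidifferential
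operators at the singular points, or that the result is independent of the choices
made.
\end{remark}

\begin{corollary}
Let a reductive group $G$ act on a smooth affine variety $Z$. Then every Poisson
bracket on $\cO(Z)^G$ can be quantized, whether or not it comes from a bracket on
$Z$.
\end{corollary}

\begin{proof}
The quotient has rational singularities \cite{Bo}.
\end{proof}

\begin{corollary}
Let $(X,\Delta)$ be a Kawamata log terminal pair with $\Delta\ge0$. Suppose that
$X$ is affine, or that $X$ is projective and $-(K_X+\Delta)$ is ample. Then every
Poisson bracket on $X$ has a sheaf quantization.
\end{corollary}

\begin{proof}
The singularities of $X$ are rational \cite[Theorem 5.22]{KM}. In the projective
case $H^2(X,\cO)=0$ by the Kawamata--Viehweg vanishing theorem.
\end{proof}

\begin{corollary}
Let $X=\Spec A$ be a Cohen--Macaulay variety whose singularities are rational
outside a closed subset of codimension at least four. Then every Poisson bracket
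on $A$ can be quantized.
\end{corollary}

\begin{proof}
Let $X'$ be the complement of that subset. Then $H^i(X',\cO)=H^i(X,\cO)$ for
$i\le2$. Apply Theorem \ref{main} b) and Proposition \ref{glob} a) to $X'$.
\end{proof}

For arbitrary singularities we obtain the following counterpart of the last
corollary of \cite{Do}.

\begin{corollary}
Let $f$ be a Poisson bracket on any variety $X$. There is a projective birational
morphism $Y\to X$, with $Y$ terminal, such that $f$ extends to $Y$ and has an
algebroid quantization on $Y$.
\end{corollary}

\begin{proof}
The bracket extends to the normalization \cite{Kal}, and then to a terminal model
$Y$ by Theorem \ref{ext}. The singularities of $Y$ are rational.
\end{proof}

\section{Normal surfaces}
\label{S7}

For a surface the hypothesis $R^2\nu_*\cO_{\Xt}=0$ is automatic. If
$R^1\nu_*\cO_{\Xt}\ne0$, a function on the resolution might fail to lift to the
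quantization. We exclude this by comparison with Hochschild homology.

Let $Y$ be a smooth variety. Denote by $\cD$ the sheaf of dg Lie algebras of
polydifferential operators; operators with $k\ge0$ arguments have degree $k-1$.
Denote by $\cC$ its dg module of completed Hochschild chains. It lies in degrees
at most zero, and $\cC^0=\cO$. We use the formality theorem for chains, due to
Shoikhet and Dolgushev, in the global form \cite[Theorems 1.1 and 1.2]{CRV}. It
says that the pair $(\cD,\cC)$ is connected by a chain of
$L_\infty$-quasi-isomorphisms of sheaves to the pair
$(\wedge^{\bullet+1}T,\Omega^{-\bullet})$. The latter has zero differentials, the
Schouten bracket, and the action by Lie derivatives. On cohomology sheaves the
chain induces the Hochschild--Kostant--Rosenberg isomorphisms.

Let $\RG$ denote derived global sections on $Y$, computed by the Thom--Sullivan
construction. It preserves commutative algebras, Lie algebras, modules and
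$L_\infty$-quasi-isomorphisms (see the appendices of \cite{VdB}). We also use two
standard facts. First, $L_\infty$-quasi-isomorphisms of pairs give bijections
between gauge classes of Maurer--Cartan elements divisible by $\h$, and
quasi-isomorphisms between the corresponding twisted modules (see \cite{Dol}).
Second, by the perturbation lemma, a complex $(V[[\h]],d+O(\h))$ is homotopy
equivalent to a complex $(H(V,d)[[\h]],\delta)$ with $\delta=O(\h)$. We call the
latter its minimal model.

\begin{theorem}
\label{surf}
Let $X=\Spec A$ be a normal affine surface. Then every Poisson bracket $f$ on $A$
can be quantized.
\end{theorem}

\begin{proof}
By Theorem \ref{ext}, $f$ extends to the minimal resolution $Y$. The fibers of
$Y\to X$ have dimension at most one, so coherent sheaves on $Y$ have no cohomology
above degree one. The space $H^1(Y,\cO)$ has finite dimension $g$, and
$H^1(Y,\Omega^2)=0$ by the Grauert--Riemenschneider theorem.

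Twist $\RG(\Omega^{-\bullet})[[\h]]$ by the Maurer--Cartan element $\h f$. In the
minimal model, the coefficient of $\h^r$ in the differential maps $H^i(\Omega^j)$
to $H^{i-r+1}(\Omega^{j-r})$. The top degree is one, and the term in that degree
is $H^1(\cO)[[\h]]$. The only component of the differential arriving there is
$\h L_f:H^1(\Omega^1)\to H^1(\cO)$. On $1$-forms $L_f=\pm\iota_fd$, so this
component factors through $H^1(\Omega^2)=0$. Thus the first cohomology of the
twisted complex is a free $\C[[\h]]$-module of rank $g$.

Let $\mu\in\h\RG(\cD)[[\h]]$ be a Maurer--Cartan element corresponding to $\h f$,
and let $C_\mu$ be the complex $\RG(\cC)[[\h]]$ twisted by $\mu$. Then
\begin{equation}
\label{free}
H^1(C_\mu)\cong\C[[\h]]^g.
\end{equation}
Write $\mu=\mu_0+\mu_1+\mu_2$, where $\mu_k$ has $k$ arguments and degree $2-k$
with respect to $\RG$. By the Maurer--Cartan equation, the lowest coefficient of
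$\mu_0$ is a $2$-cocycle in $\RG(\cO)$. It is a coboundary, so a gauge
transformation removes it. Continuing order by order, we may assume that
$\mu_0=0$.

The Maurer--Cartan equation now says that $O_\mu=\RG(\cO)[[\h]]$ is a dg algebra,
with the differential corrected by $\mu_1$ and the product corrected by $\mu_2$.
Moreover, $O_\mu$ is a subcomplex of $C_\mu$, because the operators of
nonnegative degree preserve $\cC^0$. Its minimal model has the form
$$\delta:A[[\h]]\longrightarrow H^1(Y,\cO)[[\h]].$$
The minimal model of $C_\mu$ also ends in degree one. In that degree the map
between the two models is an isomorphism, since modulo $\h$ it is the isomorphism
$H^1(Y,\cO)\to H^1(Y,\cC)$. So the cokernel of $\delta$ maps onto $H^1(C_\mu)$.
Comparing ranks and using (\ref{free}), we get $\delta=0$.

Therefore $A_\h=H^0(O_\mu)$ is a deformation of $A$. It has a unit, as does every
formal deformation of a unital algebra. The algebra $\RG(\cO)$ is commutative, so
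the commutator in $A_\h$ is the skew-symmetrization of $\mu_2$. Modulo $\h^2$ this
is $\h f$, up to the nonzero constant that normalizes the
Hochschild--Kostant--Rosenberg map. Rescaling $\h$ completes the proof.
\end{proof}

\section{A nonquantizable bracket on a normal threefold}
\label{S8}

Let $C$ be a smooth projective curve of genus two, and let $o\in C$ be a point
which is not a Weierstrass point. Choose an affine neighborhood $S$ of $o$ and a
function $s$ on $S$ such that $o$ is the only zero of $s$ and $ds$ vanishes
nowhere. Put $\Sigma=C\times S$, and let $\partial=\partial/\partial s$ act along
the second factor. Let $\Delta\subset\Sigma$ be the diagonal, and let $D$ be the
pullback of a reduced effective canonical divisor from the first factor. For
$d\in\mathbb{Z}$ consider the sheaf of rational functions
$$\cL_d=\cO_\Sigma\big(d(\Delta-o\times S)+\lfloor d/5\rfloor D\big),$$
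and put
$$A=\bigoplus_{d\ge0}H^0(\Sigma,\cL_d)\,t^d\subset\C(\Sigma)[t].$$
The $\mathbb{Q}$-divisor $\Delta-o\times S+D/5$ has positive degree on the fibers
of $\Sigma\to S$, so it is ample. Hence its section ring $A$ is a finitely
generated normal domain of dimension three (see \cite{De}). For homogeneous
$a\in A$ of positive degree divisible by $5$, the sets $\Sigma_a=\{a\ne0\}$ are
affine and form a basis of the topology, and
$A[a^{-1}]=\bigoplus_{d\in\mathbb{Z}}H^0(\Sigma_a,\cL_d)\,t^d$.

The commuting vector fields $t\,\partial/\partial t$ and $\partial$ define a
Poisson bracket on the field of fractions of $A$:
\begin{equation}
\label{br}
f(at^d,bt^e)=(d\cdot a\,\partial b-e\cdot b\,\partial a)\,t^{d+e}.
\end{equation}
It preserves $A$. Indeed, let $m$ be a local generator of $\cL_1$, and let $c$ be
a local equation of $D$ with $\partial c=0$. For $a=a_0m^dc^{-i}$ and
$b=b_0m^ec^{-j}$, the expression in parentheses equals
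$m^{d+e}c^{-i-j}(d\cdot a_0\partial b_0-e\cdot b_0\partial a_0)$.

\begin{theorem}
\label{counter}
The Poisson bracket (\ref{br}) on the normal domain $A$ has no quantization.
\end{theorem}

We will see that any quantization is built from line bundles twisted by an
automorphism, like the rings of Artin and Van den Bergh \cite{AV}. The five
bundles $\cL_5,\dots,\cL_9$ restrict to $\omega_C$ on $C\times o$, and flatness
forces each of their deformations to remain canonical on some fiber. These five
conditions turn out to be incompatible.

\begin{proof}
Suppose that $A_\h$ is a quantization.

\emph{1. The grading.} Lift $s$ to $\hat s\in A_\h$. By (\ref{br}), the derivation
$\theta(x)=\h^{-1}[x,\hat s]$ reduces modulo $\h$ to the degree operator of $A$.
Hence $B=A_\h/\h^4A_\h$ is the direct sum of the generalized eigenspaces
$B_d=\ker(\theta-d)^4$, $d\ge0$. This is an algebra grading which lifts the
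grading of $A$.

Inner derivations of $B$ are nilpotent, so the powers of any element form an Ore
set. Localize $B$ at homogeneous lifts of the elements $a$ above. The result
depends only on $\Sigma_a$, since an element invertible modulo $\h$ is invertible.
We obtain a sheaf of graded algebras $\bigoplus_{d\in\mathbb{Z}}\cB_d$ on
$\Sigma$, flat over $\C[\h]/\h^4$, with $\cB_d/\h\cB_d=\cL_d$. Since $B$ maps onto
$A$,
\begin{equation}
\label{lift}
H^0(\Sigma,\cB_d)\to H^0(\Sigma,\cL_d)\quad\text{is surjective for }d\ge0.
\end{equation}

\emph{2. The automorphism.} The sheaf $\cB_0$ is commutative. Otherwise the lowest
term of its commutator would be a nonzero bivector field on $\Sigma$, and there
are none because $H^0(C,T_C)=0$. Each $\cB_d$ is an invertible $\cB_0$-module on
either side. For a local generator $m$ of $\cB_1$, the rule $ma=\sigma(a)m$
defines an automorphism $\sigma$ of $\cB_0$, independent of $m$. By (\ref{br}),
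$\sigma\equiv1+\h\partial\pmod{\h^2}$. So $\log\sigma=\h v$, where $v$ is a
derivation of $\cB_0/\h^3\cB_0$ which lifts $\partial$.

From now on we reduce everything modulo $\h^3$, keeping the notation, and put
$R=\C[\h]/\h^3$. We regard the $\cB_d$ as left modules. By (\ref{lift}),
$S'=\Spec H^0(\cB_0)$ is a flat deformation of $S$ over $R$. The scheme
$\Sigma'=(\Sigma,\cB_0)$ is a smooth proper family of curves over $S'$.

The completed local ring of $S'$ at $o$ is $R[[\hat s]]$, and
$v(\hat s)\equiv1\pmod\h$. Hence this ring has a coordinate $z\equiv s\pmod\h$
with $v(z)=1$. Let $C'$ be the curve $z=0$ over $R$. Taylor expansion along $v$
identifies the completion of $\Sigma'$ along $C\times o$ with
$C'\times_R\Spf R[[z]]$. Under this identification $\sigma$ is the shift
$z\mapsto z+\h$.

Consider a line bundle on this completion whose restriction to $C$ is trivial. Its
transition functions can be chosen congruent to $1$ modulo $(\h,z)$. Their
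logarithms define a class in $(\h,z)V[[z]]$, where $V=H^1(C',\cO)\cong R^2$. Let
$\gamma(z)$ and $\beta(z)$ be the classes of $\cB_1$ and
$\cB_5\otimes\omega_{C'/R}^{-1}$. Modulo $\h$, and up to sign, $\gamma$ is the
Abel--Jacobi map. Its components are thus the integrals from $o$ of a basis of
regular $1$-forms on $C$. Since $o$ is not a Weierstrass point, there are such
forms with vanishing orders $0$ and $1$ at $o$. So in a suitable basis of $V$,
\begin{equation}
\label{aj}
\gamma\equiv\big(z+O(z^2),\ z^2+O(z^3)\big),\qquad\beta\equiv5\gamma\pmod\h .
\end{equation}

Let $0\le k\le4$. If $m$ and $m'$ are local generators of $\cB_1$ and $\cB_5$,
then $m^km'$ generates $\cB_{5+k}$, because this is so modulo $\h$. For local
sections $g,g'$ of $\cB_0$ we have
$$(gm)^kg'm'=g\,\sigma(g)\cdots\sigma^{k-1}(g)\,\sigma^k(g')\,m^km'.$$
Therefore the class of $\cB_{5+k}\otimes\omega_{C'/R}^{-1}$ is
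$$\beta_k(z)=\sum_{j=0}^{k-1}\gamma(z+j\h)+\beta(z+k\h).$$

\emph{3. Each $\beta_k$ has a zero in $\h R$.} The cohomology of $\cB_{5+k}$ is
computed, compatibly with base change, by a complex $P^0\to P^1$ of finitely
generated projective modules on $S'$. By (\ref{lift}), its kernel maps onto the
kernel of its reduction modulo $\h$. This means that $\mathrm{Tor}_1^R(\,\cdot\,,\C)$
vanishes on the cokernel. So $H^1(\cB_{5+k})$ is flat over $R$. Let $N$ be its
localization at $o$. The fiber of $N$ at $o$ is $H^1(C,\omega_C)=\C$, so $N$ is a
cyclic module.

Suppose that $Q$ is an Artin quotient of $R[[z]]$ and that $N\otimes Q\cong Q$. By
relative Serre duality, such an isomorphism corresponds to a map from $\cB_{5+k}$
to the relative canonical sheaf on the curve over $Q$. Its restriction to $C$ is a
nonzero endomorphism of $\omega_C$, so the map is an isomorphism. Consequently
$\beta_k$ vanishes in $V\otimes_RQ$.

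By (\ref{aj}), this cannot happen for $Q=R[[z]]/(\h,z^2)$. Hence $N/\h N=\C$, and
by flatness $N$ is free of rank one over $R$. Thus $N=R[[z]]/(z-u_k)$ for some
$u_k\in\h R$. Taking this ring for $Q$, we obtain
\begin{equation}
\label{zero}
\beta_k(u_k)=0,\qquad k=0,1,2,3,4.
\end{equation}

\emph{4. The contradiction.} Write $u_k\equiv w_k\h\pmod{\h^2}$. By (\ref{aj}),
modulo $(\h,z)^2$ the first components of $\gamma$ and $\beta$ have the form
$z+a\h$ and $5z+b\h$. The coefficient of $\h$ in the first component of
(\ref{zero}) gives
\begin{equation}
\label{first}
(k+5)\,w_k=p(k),\qquad p(k):=-\frac{k(k-1)}2-(a+5)k-b.
\end{equation}
Modulo $(\h,z)^3$, the second components of $\gamma$ and $\beta$ have the form
$$z^2+a_1\h+a_2\h z+a_3\h^2\qquad\text{and}\qquad5z^2+b_1\h+b_2\h z+b_3\h^2.$$
The coefficient of $\h^2$ in the second component of (\ref{zero}) gives
$$\sum_{j=0}^{k-1}\big((w_k+j)^2+a_2(w_k+j)+a_3\big)+5(w_k+k)^2+b_2(w_k+k)+b_3=0.$$
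After summation over $j$ this becomes
$$(k+5)\,w_k^2+\big(k^2+l_1(k)\big)w_k+\frac{k^3}3+l_2(k)=0,$$
where $l_1$ and $l_2$ are fixed polynomials of degree at most one and two.
Multiplying by $k+5$ and using (\ref{first}), we get
$$p(k)^2+\big(k^2+l_1(k)\big)p(k)+(k+5)\Big(\frac{k^3}3+l_2(k)\Big)=0.$$
The left side is a polynomial in $k$ of degree four, with leading coefficient
$\frac14-\frac12+\frac13=\frac1{12}$. It cannot vanish at the five points
$k=0,\dots,4$. The theorem is proved.
\end{proof}

\begin{remark}
The variety $Z=\Spec_\Sigma\bigoplus_{d\ge0}\cL_d$ is proper and birational over
$X=\Spec A$. Locally over $\Sigma$ it is given by one equation $x^5=cy$, so its
singularities are rational. Since $H^2(Z,\cO)=\bigoplus H^2(\Sigma,\cL_d)=0$, we
have $R^2\nu_*\cO_{\Xt}=0$. Thus the condition on $R^1$ in Theorem \ref{main}
cannot be omitted. We do not know whether the condition on $R^2$ can be.
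\end{remark}

\end{document}
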